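# Least-squares fitting of k exponentials in quasi-polynomial time from nearly k samples

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fitting a sum of $k$ exponentials to data is the basic nonconvex problem of spectral estimation. We show that its global optimum can be approximated, for arbitrary data of length $N$ and every $k$, in time $\exp(O(\log^3(N/\delta)))$, where $\delta$ is the additive error relative to the energy of the data. The same holds for the nearest Hankel matrix of rank at most $k$. We also show that $k\cdot\mathrm{polylog}$ samples suffice for a near-optimal fit with at most $k$ terms, in discrete or continuous time. The best previous running time for such a fit was $\tilde O(k)^{O(k)}$. No separation, incoherence or conditioning assumption is made.

## 1. Introduction

Write $e(\theta)=e^{2\pi i\theta}$. We consider two settings.

* **Discrete.** The data is $y\in\mathbb C^N$, with $N\ge2$ and $k\le N$. The class $\mathcal E_k$ consists of the signals $x(t)=\sum_{j\le k}c_j\zeta_j^t$, $0\le t<N$, with nodes $\zeta_j\in D$. The set $D$ may be $\mathbb C$ (arbitrary damping), the closed unit disc, the unit circle, or a nondegenerate arc of that circle or real interval.
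* **Continuous.** The data is $y\in L^2[0,T]$. The class $\mathcal E_k$ consists of the signals $\sum_{j\le k}c_je(f_jt)$ with $f_j\in[-F,F]$.

Norms are $\ell^2$ or $L^2$ norms. Put
$$\mathrm{OPT}(y)=\inf_{x\in\mathcal E_k}\|y-x\| .$$
In discrete time this minimization is maximum-likelihood estimation under white Gaussian noise. An algorithm is *proper* if its output lies in $\mathcal E_k$.

### Previous results

Spectral compressed sensing replaces this problem by Hankel matrix recovery under extra assumptions. Wu, Cai, Xu and Yang [1] recover a noiseless signal from $O(\kappa^2k\log k\log^2N)$ Gaussian measurements, where $\kappa$ is the Hankel condition number. The corresponding guarantees for time samples assume incoherence [2, 3].

Without such assumptions, the known efficient algorithms are improper. Chen, Kane, Price and Song [4] gave the first one in continuous time. Song, Sun, Weinstein and Zhang [5] use $\tilde O(k^4)$ samples and output $\tilde O(k^4)$ frequencies. Musco and Sheth [6] treat discrete time with $\mathrm{poly}(k,\log N)$ samples.

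The strongest results I know are those of Cai, Chen, Shao and Wang [7], for undamped signals in continuous time. Given $y=x+g$ with $x\in\mathcal E_k$, they achieve error $O(\|g\|+\delta\|x\|)$ for constant $\delta$ in two ways:

* improperly, with $\tilde O(k)$ samples and time, through a sparsity bound that grows polynomially in $1/\delta$;
* properly, with $\tilde O(k/\delta^4)$ samples and time $\tilde O(k)^{O(k)}$, improving on Chen and Price [8].

Even when all of $y$ is read, the previous global methods known to me are exponential in $k$. They search a net of node sets [7, 8] or compute all critical points [9]. The rank-one Hankel problem is solved in [10].

### New results

Let $0<\epsilon,\delta<1$. We count arithmetic operations, comparisons, rounding, elementary functions and uniform random draws at unit cost.

**Theorem 1 (global optimization).** In the discrete setting, a deterministic algorithm finds $\hat x\in\mathcal E_k$ with
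$$\|y-\hat x\|^2\le \mathrm{OPT}(y)^2+\delta\|y\|^2$$
in time $\exp(O(\log^3(N/\delta)))$.

In the same time, given an $n_1\times n_2$ Hankel matrix $Y$ with $n_1+n_2-1=N$, it finds a Hankel matrix $X$ of rank at most $k$ that minimizes $\|Y-X\|_F^2$ among such matrices to within $\delta\|Y\|_F^2$.

For the sampling results, put $P=R=2N/(\epsilon\delta)$ in the discrete setting. In the continuous setting put $R=2k/(\epsilon\delta)$ and $P=(1+FT)R$.

**Theorem 2 (high-accuracy sketch).** In either setting, an algorithm reads $O(k\epsilon^{-2}\log^6P)$ nonadaptive samples of $y$ and runs in time $k\epsilon^{-2}\log^{O(1)}P$. With probability at least $0.99$ it returns an explicit function $\tilde y$ such that

1. $\|y-\tilde y\|\le7\,\mathrm{OPT}(y)+\delta\|y\|$;
2. $|\langle y-\tilde y,z\rangle|\le\epsilon\,(\mathrm{OPT}(y)+\delta\|y\|)\,\|z\|$ for all $z\in\mathcal E_{2k}$.

**Theorem 3 (proper learning).** In either setting, an algorithm reads $O(k\epsilon^{-2}\log^6P)$ nonadaptive samples of $y$. With probability at least $0.99$ it returns $\hat x\in\mathcal E_k$ with
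$$\|y-\hat x\|\le(1+\epsilon)\,\mathrm{OPT}(y)+\delta\|y\|.$$
Its running time is $k\epsilon^{-2}\log^{O(1)}P+\exp(O(\log^3R))$.

Compared with the proper learner of [7], the time falls from exponential to quasi-polynomial in $k$. The sample count depends on $1/\delta$ polylogarithmically instead of polynomially, and the fit is within $1+\epsilon$ of optimal. At least $k$ samples are needed even when the nodes are known.

The algorithm of Theorem 1 has large constants and is not meant to be practical. Whether polynomial time is possible remains open.

### Method

The fitting error involves the inverse of a Gram matrix that couples all nodes and can be exponentially ill-conditioned. We eliminate this inverse by guessing the roots of one orthogonal polynomial along with the nodes. The Christoffel–Darboux formula then gives a well-conditioned test of the guess.

The result is an energy with only pairwise interactions between points ordered around a circle. The interactions across any cut have numerical rank $O(\log^2(N/\delta))$, so dynamic programming minimizes the energy. The rank estimate is that of the fast multipole method [11]. The dynamic program uses state trimming, as in [12, 13].

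## 2. Proof of Theorem 1

The case $k=N$ is interpolation, so assume $1\le k<N$. Normalize $\|y\|=1$, and put $n=N-k$ and $h=\bar y$. It suffices to achieve additive error $O(\delta)$.

### 2.1 Polynomials

Identify a vector $f$ with the polynomial $\sum_tf_tz^t$. Its norm is then the $L^2$ norm on the unit circle with normalized measure.

A *factor* with parameter $\alpha$, where $|\alpha|\le1$, is one of the polynomials $z-\alpha$ and $1-\bar\alpha z$. For $|\alpha|=1$ these two kinds agree up to a unimodular constant. A node $\zeta$ is the root of a factor of the first kind if $|\zeta|\le1$, and of the second kind otherwise. Call that factor *admissible* if $\zeta\in D$.

Let $p$ be a product of $k$ admissible factors. Let $\Pi_p$ be the orthogonal projector of $\mathbb C^N$ onto $\{pq:\deg q<n\}$. If the nodes are distinct, this subspace is the orthogonal complement of the vectors $(\bar\zeta_j^{\,t})_t$. The least squared error with these nodes is therefore $h^*\Pi_ph$.

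**Lemma 4.** Let $f=\ell_1\cdots\ell_mq$, where the $\ell_j$ are factors and $m+\deg q\le N$. Moving each parameter by at most $\gamma\le N^{-2}$ changes $f$ by at most $2N^2\gamma\|f\|$.

*Proof.* Let $\deg g<N$ and $\ell=1-\bar\alpha z$. Then $g$ is the truncation to degree below $N$ of $\ell g\sum_{j<N}(\bar\alpha z)^j$. Hence $\|g\|\le N\|\ell g\|$. Reversing coefficients gives the same bound for $\ell=z-\alpha$. So one move changes the product by at most $N\gamma$ times its norm. Finally, $(1+N\gamma)^N-1\le2N^2\gamma$. ∎

Such a move changes $\Pi_p$ by $O(N^2\gamma)$ in operator norm. Repeated nodes can thus be separated inside $D$ at arbitrarily small cost, and
$$\mathrm{OPT}(y)^2=\inf_p h^*\Pi_ph .$$
It suffices to find a near-minimizer $p$. The coefficients of $\hat x$ then follow by linear least squares.

### 2.2 A certificate for the projector

For $\kappa\in\mathbb R$ and $|\beta_1|,\dots,|\beta_n|\le1$, put
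$$\phi=e^\kappa\prod_j(z-\beta_j),\qquad \phi^\#=e^\kappa\prod_j(1-\bar\beta_jz),\qquad a=p\phi,\qquad b=p\phi^\#.$$
Identify an $N\times N$ matrix $M$ with the kernel $M(z,w)=\sum_{s,t}M_{st}z^s\bar w^t$. Define
$$K(z,w)=\frac{b(z)\overline{b(w)}-a(z)\overline{a(w)}}{1-z\bar w},\qquad J_h(p,\phi)=h^*Kh+\lambda\left(\|I-K\|_F^2-k\right).$$

**Lemma 5.** The kernel $K$ is that of a Hermitian $N\times N$ matrix. For every $h\in\mathbb C^N$ and $\lambda>0$:

(a) $J_h(p,\phi)\ge h^*\Pi_ph-\|h\|^4/(4\lambda)$ for every $\phi$.

(b) For each $p$ there is a $\phi$ with $J_h(p,\phi)=h^*\Pi_ph$, $\|a\|=\|b\|=1$ and $|\kappa|\le N^2$.

*Proof.* The expression $\phi^\#(z)\overline{\phi^\#(w)}-\phi(z)\overline{\phi(w)}$ is a polynomial in $z,\bar w$ that vanishes when $z\bar w=1$. Its quotient by $1-z\bar w$ has degree below $n$ in each variable. So $K$ is Hermitian and $K=\Pi_pK\Pi_p$. By Pythagoras,
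$$\|I-K\|_F^2=k+d^2,\qquad d=\|\Pi_p-K\|_F .$$
Thus $J_h\ge h^*\Pi_ph-d\|h\|^2+\lambda d^2$, which gives (a).

For (b), let $\phi_0,\phi_1,\dots$ be the orthonormal polynomials for the measure $|p(e^{i\theta})|^2d\theta/2\pi$, with positive leading coefficients. We use two classical facts [14, §11.4]. The zeros of $\phi_n$ lie in the open unit disc, and
$$\sum_{j<n}\phi_j(z)\overline{\phi_j(w)}=\frac{\phi_n^\#(z)\overline{\phi_n^\#(w)}-\phi_n(z)\overline{\phi_n(w)}}{1-z\bar w}.$$
The polynomials $p\phi_j$, $j<n$, are an orthonormal basis of the range of $\Pi_p$. So $\phi=\phi_n$ gives $K=\Pi_p$ and $\|a\|=\|b\|=1$.

A product of $N$ factors has norm at most $2^N$, and at least $N^{-N}$ by the proof of Lemma 4. This bounds $\kappa$. ∎

Take $\lambda=1/\delta$. We now express $J_h$ through values of $a$ and $b$. Let
$$\theta_j=\theta_0+\pi j/N,\qquad \omega_j=e^{i\theta_j}\quad(0\le j<2N),\qquad C_{jl}=(1-\omega_j\bar\omega_l)^{-1},$$
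where $\theta_0\in[0,\pi/N)$ is chosen below. For the rest of this section, $a_j,b_j,h_j$ denote values at $\omega_j$.

Evaluation at the even points, divided by $\sqrt N$, is unitary on $\mathbb C^N$. The same holds for the odd points. For $j$ even and $l$ odd, the identity matrix has kernel $I(\omega_j,\omega_l)=2C_{jl}$. Therefore
$$J_h=\frac1{N^2}\sum_{\substack{j\text{ even}\\ l\text{ odd}}}\Big[\operatorname{Re}\big(C_{jl}(b_j\bar b_l-a_j\bar a_l)\bar h_jh_l\big)+\lambda|C_{jl}|^2\,|2-b_j\bar b_l+a_j\bar a_l|^2\Big]-\lambda k. \tag{1}$$

Regard (1) as a function $J$ of arbitrary numbers $a_j,b_j$. On the set $|a_j|,|b_j|\le8N$, both $|J|$ and its Lipschitz constant in the maximum norm are at most some $H_0=(N/\delta)^{O(1)}$.

### 2.3 Minimizing pairwise energies

Consider ordered *sites* $1,\dots,m$, each with its own finite set of *options*. A choice $o$ of one option per site has real energy
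$$E(o)=\sum_vE_v(o_v)+\sum_{v<v'}Q(o_v,o_{v'}).$$
The *cut matrix* after site $c$ is the block of $Q$ whose rows are the options of sites $v\le c$ and whose columns are the options of sites $v'>c$.

**Lemma 6.** Suppose there are at most $H$ options in total, $|Q|\le H$, and $0<\tau<1/2$. Suppose every cut matrix is entrywise within $\tau$ of a real matrix of rank at most $r$. Then $E$ can be minimized to within $4m^3\tau$ in time $(H/\tau)^{O(r+1)}$.

*Proof.* A prefix $(o_1,\dots,o_c)$ has an internal energy. It also has a *field* $\sum_{v\le c}Q(o_v,\cdot)$, which is a function on the later options.

Sweep the sites in order, keeping a list of prefixes. At each site, extend every listed prefix by every option. Scan the extensions in increasing order of internal energy. Keep one only if its field is at maximum-norm distance more than $4m\tau$ from the fields of all those already kept.

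A discarded prefix has a kept substitute with no larger internal energy and a field within $4m\tau$. The substitution raises the energy of any completion by at most $4m^2\tau$. Over all sites the loss is at most $4m^3\tau$.

Each field has norm at most $mH$ and lies within $m\tau$ of a fixed subspace of dimension at most $r$. The kept fields therefore give $2m\tau$-separated points in a ball of radius $m(H+\tau)$ in that subspace. By comparing volumes, there are at most $(2+H/\tau)^r$ of them. ∎

### 2.4 Encoding the problem

The numbers $\log a_j$ and $\log b_j$ are linear in the multiplicities of the roots. We guess both the logarithms and the multiplicities, and penalize their disagreement.

Let $\gamma=(\delta/N)^{C}$ for a large absolute constant $C$. Note that $H_0$ does not depend on $C$.

Choose a set $\mathcal N$ of $O(\gamma^{-2})$ admissible factors such that every admissible factor has parameter within $\gamma$ of one of the same kind in $\mathcal N$. Choose a $\gamma$-net $\mathcal B$ of the closed disc, also of size $O(\gamma^{-2})$.

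Assign the parameter $0$ the argument $0$. Modulo $\pi/N$, the arguments of all these parameters leave a gap of length $\Omega(\gamma^2/N)$. Put $\theta_0$ in the middle of that gap. Then each $\theta_j$ is at angular distance at least $\sigma$ from every parameter and every other $\theta_l$, for some $\sigma=\Theta(\gamma^2/N)$.

Using the principal logarithm $\operatorname{Log}$, fix the branches
$$\log(\omega_j-\alpha)=i\theta_j+\operatorname{Log}(1-\alpha\bar\omega_j),\qquad \log(1-\bar\alpha\omega_j)=\overline{\operatorname{Log}(1-\alpha\bar\omega_j)}. \tag{2}$$

The sites and their options are as follows.

* One scale site chooses $\kappa\in\gamma\mathbb Z$ with $|\kappa|\le1/\gamma$.
* A site for each $\ell\in\mathcal N$ chooses a multiplicity $\mu_\ell\in\{0,\dots,k\}$.
* A site for each $\beta\in\mathcal B$ chooses a multiplicity $\nu_\beta\in\{0,\dots,n\}$.
* A grid site for each $j$ chooses $A_j,B_j\in\gamma\mathbb Z+i\gamma\mathbb Z$, of modulus at most $1/\gamma$ and real part at most $\log(4N)$.

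Put the scale site first. Order the others by the argument in $[0,2\pi)$ of their parameter or grid point, breaking ties arbitrarily.

Let $\rho$ be the vector of the residuals
$$A_j-\kappa-\sum_\ell\mu_\ell\log\ell(\omega_j)-\sum_\beta\nu_\beta\log(\omega_j-\beta),$$
$$B_j-\kappa-\sum_\ell\mu_\ell\log\ell(\omega_j)-\sum_\beta\nu_\beta\log(1-\bar\beta\omega_j),$$
together with the two counting residuals $\sum\mu_\ell-k$ and $\sum\nu_\beta-n$. Define
$$E=J\big((e^{A_j})_j,(e^{B_j})_j\big)+\gamma^{-1}\|\rho\|^2 .$$
By (1), and because $\rho$ is affine in the chosen numbers, this is a pairwise energy. The number of options and the sizes of the interactions are $(N/\delta)^{O(1)}$.

**Some choice has low energy.** Take $p$ with $h^*\Pi_ph\le\mathrm{OPT}^2+\delta$, and take $\phi$ from Lemma 5(b). Round the factors of $p$ to $\mathcal N$, the roots of $\phi$ to $\mathcal B$, and $\kappa$ to $\gamma\mathbb Z$.

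By Lemma 4, $a$ and $b$ move by $O(N^2\gamma)$ in norm. Their grid values move by $O(N^3\gamma)$ and have modulus at most $2N$. The logarithms of these values, summed according to (2), have modulus $O(N^2+N\log(1/\sigma))$. Rounding these logarithms therefore gives permitted options $A_j,B_j$, with each residual at most $\gamma$ in modulus. For large $C$,
$$\min E\le\mathrm{OPT}^2+\delta+O(H_0N^3\gamma)+4N\gamma\le\mathrm{OPT}^2+2\delta. \tag{3}$$

**Low energy gives a good fit.** Suppose $E\le4$. Since $J\ge-H_0$, we have $\|\rho\|^2\le\gamma(4+H_0)<1/4$. The counting residuals are integers, so they vanish. The multiplicities and $\kappa$ thus define a valid pair $p,\phi$.

The true values $a_j,b_j$ for this pair have modulus at most $8N$ and lie within $8N\|\rho\|$ of $e^{A_j},e^{B_j}$. For large $C$, Lemma 5(a) gives
$$h^*\Pi_ph\le E+8NH_0\sqrt{\gamma(4+H_0)}+\delta/4\le E+\delta. \tag{4}$$

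**The cuts have low rank.**

**Lemma 7.** Let $\Phi(u)$ be $\operatorname{Log}(1-u)$, $(1-u)^{-1}$ or $(1-u)^{-2}$, and let $0<\tau<1/2$. Fix a cut. Let $j$ range over the grid sites on one side, and let $\alpha$ range over the parameters and grid points on the other side. Then the matrix $\Phi(\alpha\bar\omega_j)$ is entrywise within $\tau$ of a matrix of rank $O(\log(1/\sigma)\log(1/(\sigma\tau)))$.

*Proof.* Let $[\theta',\theta'']$ be the smallest interval containing these $\theta_j$. Put $U=(\theta'-\sigma/2,\theta''+\sigma/2)$. For $\operatorname{Re}\theta\in U$, the number $\alpha e^{-i\theta}$ is zero or makes an angle at least $\sigma/2$ with the positive axis. So $\Phi(\alpha e^{-i\theta})$ is analytic and $O(\sigma^{-2})$ on the rectangle $\operatorname{Re}\theta\in U$, $|\operatorname{Im}\theta|<2\pi$.

Cover $[\theta',\theta'']$ by $O(\log(1/\sigma))$ intervals whose concentric doubles lie in $U$. On each interval, Cauchy's estimates show that the degree-$d$ Taylor polynomial at the centre has error $O(\sigma^{-2}2^{-d})$. The resulting space of piecewise polynomials does not depend on $\alpha$. Take $d=O(\log(1/(\sigma\tau)))$. ∎

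For $|u|=1$ we have $|1-u|^{-2}=-u(1-u)^{-2}$. Hence the interaction in (1) is a sum of $O(1)$ terms of the following form: a function of one option, times a function of the other, times a kernel from Lemma 7 or its conjugate.

For the penalty, write $\rho=M\xi+\rho_0$, where $\xi$ lists the chosen numbers. Assign the two residuals indexed by $j$ to grid site $j$, and the counting residuals to the scale site. A cut splits $M$ into four blocks, and the interaction across it is
$$2\gamma^{-1}\operatorname{Re}\ \xi_1^*\,(M_{11}^*M_{12}+M_{21}^*M_{22})\,\xi_2 .$$
By (2), each of $M_{12}$ and $M_{21}$ consists of $O(1)$ blocks covered by Lemma 7 up to sign and conjugation, plus a matrix of rank $O(1)$. The latter accounts for the terms $i\theta_j$, the column of $\kappa$ and the counting rows.

All dimensions, entries and multipliers here are $(N/\delta)^{O(1)}$, so approximation errors grow by at most such a factor. Taking real parts at most doubles a rank. Lemma 6 therefore applies with $\tau=\delta/(4m^3)$ and $r=O(\log^2(N/\delta))$.

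In time $\exp(O(\log^3(N/\delta)))$ it finds a choice with $E\le\mathrm{OPT}^2+3\delta\le4$, by (3). Now (4) proves the first part of Theorem 1.

### 2.5 Hankel matrices

We may assume $k<\min(n_1,n_2)$. The Hankel matrices of rank at most $k$ are then the closure of those generated by $\mathcal E_k$ with $D=\mathbb C$ [15, Prop. 9.7].

The Hankel matrix generated by $v$ has squared Frobenius norm $\|v\|_{\mathsf H}^2=\sum_td_t|v_t|^2$, where $1\le d_t\le N$ and
$$d(u):=\sum_td_tu^t=\frac{(1-u^{n_1})(1-u^{n_2})}{(1-u)^2}.$$
Let $h$ generate $\bar Y$, normalized so that $\|h\|_{\mathsf H}=1$. Take $\lambda=N^5/\delta^2$, and minimize
$$\|x-h\|_{\mathsf H}^2+(N/\delta)\,J_x(p,\phi) \tag{5}$$
over $p$, $\phi$ and $\|x\|\le N$.

By Lemma 5(b), the values of (5) come arbitrarily close to the Hankel optimum with $\Pi_px=0$ and $\|x\|\le1$. By Lemma 5(a), every value of (5) is at least
$$\|x-h\|_{\mathsf H}^2+(N/\delta)\|\Pi_px\|^2-\delta/4\ \ge\ (1+\delta)^{-1}\|(I-\Pi_p)x-h\|_{\mathsf H}^2-\delta/4 .$$
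The vector $(I-\Pi_p)x$ satisfies a recurrence of order $k$. For a near-minimizer of (5), its conjugate therefore generates the required matrix.

To encode (5), let grid site $j$ also choose $X_j\in\gamma\mathbb Z+i\gamma\mathbb Z$ with $|X_j|\le N$, to be used for $x(\omega_j)$ in (1). Define $x$ by interpolating the even $X_j$. For each odd $l$, add the residual
$$X_l-x(\omega_l)=X_l-\frac2N\sum_{j\text{ even}}C_{lj}X_j .$$
The first term of (5) is pairwise, because
$$\|v\|_{\mathsf H}^2=N^{-2}\sum_{j,j'\text{ even}}\overline{v(\omega_j)}\,d(\omega_j\bar\omega_{j'})\,v(\omega_{j'}).$$
Lemma 7 covers the new kernels, since powers of $\omega_j\bar\omega_{j'}$ have rank one. The objective again has size and Lipschitz constant $(N/\delta)^{O(1)}$, independently of $\gamma$. So the three steps of §2.4 apply unchanged. ∎

## 3. Proof of Theorem 2

Let $\mathbb A$ be $\mathbb Z$ or $\mathbb R$, according to the setting. Intervals and integrals are taken in $\mathbb A$. On an interval $Q$ we use the Fourier basis $\chi_f(t)=e(ft/|Q|)$. Here $f\in\mathbb Z$, taken modulo $|Q|$ in the discrete case. Let $P_S$ be the orthogonal projection onto the frequencies in $S$.

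### 3.1 Windowed exponential sums are sparse on the grid

Bounds of $\ell^1$ type for such signals appear in [7, 16], and [7] combines one with a discrete sparse Fourier transform. Those bounds give polynomially small tails. The next lemma gives an exponentially small tail.

**Lemma 8.** Let $V$ be a translation-invariant space of continuous functions on $\mathbb A$, of dimension at most $k$. Let $u$ be the uniform probability density on $[0,b)$, let $0\le v\le1$, and put $w=v*u^{*L}$. Let $Q$ be an interval with $|Q|\ge b$ outside which $v$ and $w$ vanish. Then there is a set $S$ with $|S|\le4k|Q|/b$ such that
$$\|wz-P_S(wz)\|_{L^2(Q)}^2\le4^{-L}\int w|z|^2\qquad\text{for all }z\in V.$$

*Proof.* Let $(\psi_j)$ be an orthonormal basis of the image of $V$ in $L^2(u)$. Put $\ell(f)=\sum_j|\int\psi_j\bar\chi_fu|^2$. Parseval's identity gives $\sum_f\ell(f)\le k|Q|/b$. Take $S=\{f:\ell(f)>1/4\}$.

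The operator $A_fg(t)=\int g(t+s)\bar\chi_f(s)u(s)\,ds$ maps $V$ to itself. For $g\in V$ we have $g(t+\cdot)\in V$, so Cauchy–Schwarz gives
$$|A_fg(t)|^2\le\ell(f)\int|g(t+s)|^2u(s)\,ds .$$
Iterating, $|A_f^Lg(0)|^2\le\ell(f)^L\int|g|^2u^{*L}$.

Apply this to $g_f(t)=\int z(t+s)\bar\chi_f(s)v(s)\,ds$, which lies in $V$. We have $A_f^Lg_f(0)=\int wz\bar\chi_f$. Hence the squared tail is at most
$$4^{-L}\int u^{*L}(t)\,\frac1{|Q|}\sum_f|g_f(t)|^2\,dt=4^{-L}\iint u^{*L}(t)\,v(s)^2|z(t+s)|^2\,ds\,dt,$$
by Parseval again. Finally use $v^2\le v$. ∎

### 3.2 A sparse Fourier transform

The next lemma uses the standard hashing method [17, 18]. We include a proof because we need a bound on every coefficient.

**Lemma 9.** Let $M\ge2$ be a power of two and $\mathcal F=\mathbb Z\cap[-M/2,M/2)$. Let $\mathbb G$ be $\mathbb R/\mathbb Z$ or its subgroup of order $M$, with the uniform probability measure. Let $h=\sum_fc_fe(ft)\in L^2(\mathbb G)$ and $0<\eta<1/2$. For an unknown $S\subset\mathcal F$ with $|S|\le K$, put $\Delta=\|h-P_Sh\|+\eta\|h\|$.

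With probability at least $1-\eta$, one can find a trigonometric polynomial $q$ with at most $2K$ terms such that
$$\|h-q\|\le4\Delta,\qquad \max_{f\in\mathcal F}|\widehat{(h-q)}(f)|\le3\Delta/\sqrt K .$$
This takes $O(K\Lambda^4)$ nonadaptive samples and time $K\Lambda^{O(1)}$, where $\Lambda=\log(KM/\eta)$.

*Proof.* Put $\mu=\Delta/\sqrt K$. For a large integer constant $C$, let $B=CK$ and $d=\lceil\log_2(CK/\eta)\rceil$. Let $G$ be the $d$-fold convolution of the uniform distribution on $\{0,\dots,B-1\}$, and put $\hat G(\theta)=\sum_sG(s)e(s\theta)$. Let $B'$ be the least power of two that is at least $8dB$.

Then $|\hat G|\le1$ everywhere, and $|\hat G|\le2^{-d}$ at distance at least $1/B$ from $\mathbb Z$. Also $|\hat G(\theta)|\ge1/2$ for $|\theta|\le1/(2B')$.

*Hashing.* Draw $\alpha$ uniformly from $\mathbb R/\mathbb Z$ in the continuous case, and from the odd multiples of $1/M$ in the finite case. For distinct frequencies $f,f'$, the point $(f'-f)\alpha$ is within $2/B$ of $\mathbb Z$ with probability at most $8/B$. In the finite case this holds because that point is uniform on the odd multiples of some $2^{-j}$ with $j\ge1$. Call this event a collision.

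For $a\in\mathbb G$, one FFT of at most $dB$ samples computes all the numbers
$$U_m(a)=\sum_sG(s)h(a+s\alpha)e(-sm/B')=\sum_{f'}c_{f'}e(f'a)\hat G(f'\alpha-m/B').$$

Fix $f\in\mathcal F$, and let $m/B'$ be nearest to $f\alpha$ modulo 1. With probability at least $0.9$ over $\alpha$, no other element of $S$ collides with $f$, and the colliding energy outside $S$ is at most $160\|h-P_Sh\|^2/B$.

For such $\alpha$ and uniform $a$, the terms with $f'\ne f$ have total mean square at most $(\mu/200)^2$. So with probability at least $0.99$ over $a$,
$$|U_m(a)-c_fe(fa)\hat G(f\alpha-m/B')|\le\mu/20. \tag{6}$$

*Location.* Suppose $|c_f|>\mu$. If (6) holds at $a$ and at $a+2^{-j}$, then $U_m(a+2^{-j})/U_m(a)$ has argument within $2\arcsin(0.1)$ of $2\pi f2^{-j}$. Given $f\bmod2^{j-1}$, the two possible values of $e(f2^{-j})$ are antipodal, so this determines the next bit of $f$.

Majority votes over $O(\Lambda)$ independent values of $a$ find all the bits with probability at least $0.9$. Run this decoding for every $m$, and repeat with $O(\Lambda)$ independent values of $\alpha$. At most $2K$ frequencies have $|c_f|>\mu$. With probability at least $1-\eta/2$, all of those in $\mathcal F$ appear in the resulting list.

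*Estimation.* For fresh $\alpha$ and $a$, (6) estimates a listed $c_f$ to within $\mu/10$ with probability at least $0.89$. Take medians of the real and imaginary parts over $O(\Lambda)$ trials. Estimate the unlisted coefficients by zero. With total probability at least $1-\eta$, every estimate on $\mathcal F$ has error at most $\mu$.

Form $q$ from the $2K$ largest estimates. If some $f\in\mathcal F$ is dropped, then at least $K$ kept frequencies lie outside $S$. One of them has a true coefficient of modulus at most $\mu$, so $|c_f|\le3\mu$. This gives the coefficient bound. It also gives $\|h-q\|^2\le2K\mu^2+9K\mu^2+\Delta^2=12\Delta^2$. ∎

### 3.3 Two estimates for real frequencies

We use Erdélyi's inequality [19, Theorem 2.3]: a sum $z$ of $k$ exponentials with real frequencies satisfies
$$\max_{[0,1]}|z|^2\le\Gamma_k\|z\|^2_{L^2[0,1]},\qquad \Gamma_k=\pi^2k^2/4. \tag{7}$$
Versions of the following consequences are known [7, 19].

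**Lemma 10.** Work in $L^2[0,1]$, with signals that have at most $k$ real frequencies each.

(a) If the frequencies of $z$ lie in $[-F,F]$, then $\|z'\|\le(2\pi F+2\Gamma_k)\|z\|$.

(b) If the frequency sets of $z_1$ and $z_2$ are at distance at least $G\ge\Gamma_k$, then $|\langle z_1,z_2\rangle|\le(\Gamma_k/G)\|z_1\|\|z_2\|$.

*Proof.* By (7), the form $\langle z_1',z_2\rangle+\langle z_1,z_2'\rangle=[z_1\bar z_2]_0^1$ has Hilbert–Schmidt norm at most $2\Gamma_k$ on any two spans of at most $k$ such exponentials.

On one span, write differentiation in Schur form $\partial=\Theta+U$. Here $\Theta=\operatorname{diag}(2\pi if_j)$ and $U$ is strictly triangular. Then $\|U\|\le\|U+U^*\|_F=\|\partial+\partial^*\|_F\le2\Gamma_k$, which proves (a).

For (b), let $X$ be the orthogonal projection from the first span to the second. Then
$$2\Gamma_k\ge\|X\partial_1+\partial_2^*X\|_F\ge(2\pi G-4\Gamma_k)\|X\|_F\ge2G\|X\|_F .\qquad∎$$

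### 3.4 The sketch

Put $\eta=c/R^2$ for a small absolute constant $c$, and put $L=\lceil\log_2(2/\eta)\rceil$.

In the continuous case, rescale time so that the domain is $[0,N)$ with $N=\lceil4L\Gamma_{2k}/\eta^2\rceil$. In the discrete case, read all of $y$ if $N<4L$. We may also restrict attention to nonzero nodes, since both conclusions pass to limits. Each $z\in\mathcal E_{2k}$ then lies in a translation-invariant space of dimension at most $2k$.

**Windows.** Let $D_j=L2^j$, and let $J$ be the largest integer with $4D_J\le N$. Let $U_j$ be a sum of $L$ independent uniform variables on $[0,2^j)$. Define the steps
$$\Phi_j(t)=\Pr(D_j+U_j\le t),\qquad\Psi_j(t)=\Pr(N-2D_j+U_j\le t).$$
Let $w_1,\dots,w_I$ be the consecutive differences of the decreasing list
$$1,\ \Phi_0,\dots,\Phi_J,\ \Psi_J,\dots,\Psi_0,\ 0$$
on $[0,N)$, extended by zero. They can be evaluated in time $L^{O(1)}$ by inclusion–exclusion. We have $I=O(\log(1/\eta))$, so $\eta I\le\epsilon\delta/100$ for small $c$.

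The steps rise on disjoint intervals. So the windows are nonnegative, sum to 1, and overlap only with their neighbours. Put $w_m^+=w_{m-1}+w_m+w_{m+1}$, with $w_0=w_{I+1}=0$. Then $w_m^+w_m=w_m$.

Let $Q_m$ be a shortest interval of power-of-two length outside which $w_m^+$ vanishes. In Lemma 9 take $M=|Q_m|$ in the discrete case, and a sufficiently large power of two $M=P^{O(1)}$ in the continuous case.

**Claim.** There is $s=O(kL)$ with the following property. For every $z\in\mathcal E_{2k}$ and $|m'-m|\le1$, some $S\subset\mathcal F$ with $|S|\le s$ satisfies
$$\|w_{m'}z-P_S(w_{m'}z)\|_{L^2(Q_m)}\le\eta\|z\|. \tag{8}$$

*Proof.* The variable $U_{j+1}$ is distributed as $U_j$ plus an independent $2^j\,\mathrm{Bin}(L,1/2)$. So each window other than the first and last has the form required by Lemma 8, with $b$ the smaller scale of its two steps. Moreover $|Q_m|/b=O(L)$. Lemma 8 gives a set of size $O(kL)$ with error at most $\eta\|z\|/2$.

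In the continuous case, $|w_{m'}'|\le1$ and Lemma 10(a) give $\|(w_{m'}z)'\|\le P^{O(1)}\|z\|$. Deleting the frequencies outside $\mathcal F$ therefore costs at most another $\eta\|z\|/2$.

Now let $w_{m'}$ be the first or last window. In the discrete case $|Q_m|=O(L)$, and we take $S=\mathcal F$. In the continuous case the window is supported on a length of at most $2L$. Then (7) and the choice of $N$ allow $S=\emptyset$. ∎

**Algorithm.** Apply Lemma 9 to each $w_my$ on $Q_m$, with $K=\lceil400s/\epsilon^2\rceil$, to obtain $q_m$. Return
$$\tilde y=\sum_mw_m^+q_m .$$
This uses $O(IK\log^4P)=O(k\epsilon^{-2}\log^6P)$ samples and the stated time. All calls succeed with probability at least $1-\eta I\ge0.99$.

**Analysis.** Fix $x\in\mathcal E_k$ with $\|y-x\|\le\mathrm{OPT}+\eta\|y\|$. We may take $x$ to be an orthogonal projection of $y$, so $\|x\|\le\|y\|$.

Take $S$ from (8) with $z=x$ and $m'=m$. The error parameter of the $m$-th call then satisfies $\Delta_m\le\|w_m(y-x)\|+2\eta\|y\|$. Since $\sum w_m^2\le1$,
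$$\bar\Delta:=\Big(\sum_m\Delta_m^2\Big)^{1/2}\le\mathrm{OPT}+3\eta\sqrt I\,\|y\|.$$

Put $r_m=w_my-q_m$ on $Q_m$, so that $y-\tilde y=\sum w_m^+r_m$. Since $\sum w_m^+\le3$ and $w_m^+\le1$,
$$\|y-\tilde y\|^2\le3\sum_m\|r_m\|^2\le48\bar\Delta^2 .$$
This proves part 1.

For part 2, let $z\in\mathcal E_{2k}$ and $|m'-m|\le1$. Split $w_{m'}z$ according to (8), and use both bounds of Lemma 9:
$$|\langle r_m,w_{m'}z\rangle|\le\Delta_m\big(3\sqrt{s/K}\,\|w_{m'}z\|+4\eta\|z\|\big).$$
Summing and applying Cauchy–Schwarz gives
$$|\langle y-\tilde y,z\rangle|\le\big(9\sqrt{s/K}+12\eta\sqrt I\big)\bar\Delta\|z\|\le\epsilon\bar\Delta\|z\|.\qquad∎$$

## 4. Proof of Theorem 3

Compute $\tilde y$ by Theorem 2, and assume that the computation succeeds. Then $\|\tilde y\|\le9\|y\|$. We show below how to find, in time $\exp(O(\log^3R))$ and without further samples, an $\hat x\in\mathcal E_k$ with
$$\|\tilde y-\hat x\|^2\le\mathrm{OPT}(\tilde y)^2+O(\delta^2)\|y\|^2. \tag{9}$$

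This suffices. For any $x\in\mathcal E_k$, put $\hat d=\|y-\hat x\|$, $d=\|y-x\|$ and $\vartheta=\epsilon(\mathrm{OPT}(y)+\delta\|y\|)$. Since $x-\hat x\in\mathcal E_{2k}$,
$$\hat d^2-d^2=\|\tilde y-\hat x\|^2-\|\tilde y-x\|^2+2\operatorname{Re}\langle y-\tilde y,x-\hat x\rangle\le O(\delta^2)\|y\|^2+2\vartheta(\hat d+d).$$
Hence $\hat d\le d+2\vartheta+O(\delta)\|y\|$. Take the infimum over $x$, and rescale $\epsilon$ and $\delta$ by constants.

In the discrete setting, (9) is Theorem 1 with accuracy $\delta^2$. In the continuous setting, rescale time to $[0,1]$ and write $F$ for the rescaled band limit. We reduce to discrete problems whose size does not depend on $F$.

**Step 1: replace the windows.** The numbers $N$, $I$ and $K$ of §3.4 are all $R^{O(1)}$. Each $q_m$ has norm $O(\|y\|)$ on $Q_m$ and at most $2K$ terms, so $\sup|q_m|\le R^{O(1)}\|y\|$.

Each $w_m^+$ is an explicit piecewise polynomial of total variation $O(1)$. Its Fourier partial sum of degree $n$ on $[0,1]$ thus has $L^2$ error $O(n^{-1/2})$. Substituting these sums with $n=R^{O(1)}$ gives a signal $v$ with $\|v-\tilde y\|\le\delta^2\|y\|$. Its set $\Xi$ of real frequencies has size at most $W$, where $k\le W=R^{O(1)}$. It is enough to achieve (9) for $v$.

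**Step 2: split into bands.** Let $G=2W\Gamma_{2W}/\delta^2$. Take the connected components of $\Xi+[-(k+1)G,(k+1)G]$ and shorten each by $G$ at both ends. Call the resulting intervals *bands*. There are at most $W$ bands, each of length $R^{O(1)}$, at mutual distance at least $2G$. Write $v=\sum_Bv_B$ accordingly.

Suppose each $z_B$ has at most $k$ frequencies, all in the band $B$. By Lemma 10(b),
$$\Big\|v-\sum_Bz_B\Big\|^2\le(1+\delta^2/2)\sum_B\|v_B-z_B\|^2 .$$

Conversely, take any $z\in\mathcal E_k$. On the union of $\Xi$ and the frequencies of $z$, join two points if their distance is less than $G$. A component that meets $\Xi$ has all its points within $kG$ of $\Xi$, and it lies in a single band.

Write $z=z_0+\sum_Bz_B$, where $z_0$ collects the components that miss $\Xi$. The signals $z_0$ and $v_B-z_B$ have mutually $G$-separated frequency sets. By Lemma 10(b),
$$\|v-z\|^2\ge(1-\delta^2/2)\sum_B\|v_B-z_B\|^2 .$$
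In particular, $z=0$ gives $\sum_B\|v_B\|^2\le2\|v\|^2$.

It therefore suffices to fit each $v_B$ using frequencies in $B\cap[-F,F]$, for each budget $k_B\le k$, with additive squared error $O(\delta^2)\|v_B\|^2$. A knapsack recursion then chooses the best budgets with $\sum k_B\le k$.

**Step 3: discretize each band.** The problem is trivial if $B\cap[-F,F]$ has at most one point. Otherwise modulate so that $B$ is centred at zero. Let $g$ have at most $2W$ frequencies, all in $B$. By Lemma 10(a),
$$\Big|\frac1{N'}\sum_{t<N'}|g(t/N')|^2-\|g\|^2\Big|\le\frac2{N'}\|g\|\|g'\|\le\frac{\delta^2}2\|g\|^2$$
for a suitable $N'=R^{O(1)}$ larger than the length of $B$.

Apply this with $g=v_B-z_B$. The band problem becomes a discrete problem of length $N'$, in which $D$ is an arc of the unit circle. Theorem 1 solves it in time $\exp(O(\log^3R))$. There are $R^{O(1)}$ such problems, which proves (9) and Theorem 3. ∎
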